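\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\del}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rad}{Rad}
\renewcommand{\epsilon}{\varepsilon}

\title{The positive mass theorem for the Bryant soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a positive mass theorem whose ground state is Bryant's steady Ricci soliton. It holds for spin manifolds of any dimension $n\geqslant 3$, allows corners, and includes the zero mass case. Consequently the Bryant soliton is the unique global maximizer of Perelman's energy among spin manifolds asymptotic to it. We also obtain the sharp bound for the boundary mean curvature of a compact spin manifold whose weighted scalar curvature has a negative lower bound. The proofs use a nonlinear Dirac equation.
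\end{abstract}

\maketitle

\section{Introduction}
The positive mass theorem of Schoen-Yau~\cite{SY79} and Witten~\cite{Wit81}, now known in all dimensions (see Brendle-Wang~\cite{BW26}), singles out Euclidean space as the ground state among asymptotically flat manifolds of non-negative scalar curvature. Miao~\cite{Miao02} extended it to metrics with corners along a hypersurface. McFeron-Sz\'ekelyhidi~\cite{MS12} then settled the zero mass case for such metrics, using the fact that the Ricci flow smooths the corner without increasing the mass.

The mass is closely tied to Perelman's energy~\cite{Per02}, of which the Ricci flow is the gradient flow. Given a metric $g$ and a function $f$, the weighted scalar curvature, and the weighted mean curvature of a hypersurface with normal $\nu$, are
\[ R_f=R+2\Delta f-|\nabla f|^2,\qquad H_f=H-\del_\nu f. \]
On an asymptotically flat manifold, if $R_f=0$ then a weighted version of the mass is minus the renormalized energy (see Haslhofer~\cite{Has11}, Deruelle-Ozuch~\cite{DO20} and Baldauf-Ozuch~\cite{BO22}). From this point of view the positive mass theorem says that flat space is not only a critical point of the energy, but a \emph{global} maximum.

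The critical points of the energy are the steady gradient Ricci solitons, and one would like to know whether a curved one can be a ground state in the same sense. The basic example is the Bryant soliton $(\mathbf{R}^n,g_B,f_B)$, $n\geqslant3$. It is rotationally symmetric, has positive curvature, and models degenerate neck pinches of the Ricci flow (see~\cite{Bry05,Bre13}). We normalize it so that $R_{f_B}=-1$. Haslhofer~\cite{Has11} renormalized the energy near steady solitons and derived the corresponding stability inequality, and Deruelle~\cite{Der15} proved that the Bryant soliton is stable under small perturbations. We prove the global statement.

As in~\cite{Miao02} we allow corners. This means that $g$ and $f$ are continuous, and smooth up to a closed hypersurface $\Sigma=\del\Omega$ from either side, where $\Omega$ is a compact domain in the interior of $M$. The curvature condition is
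\begin{equation}\label{eq:cond}
R_f\geqslant-1\ \text{ away from }\Sigma,\qquad H_f(\Sigma_-)\geqslant H_f(\Sigma_+).
\end{equation}
Here $\Sigma_-$ and $\Sigma_+$ refer to the inner and outer sides, and the normal points out of $\Omega$ in both cases. All manifolds $M$ are connected and have dimension $n\geqslant3$. The asymptotic conditions and the mass $m(g,f)$ are defined in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:pmt}
Let $M$ be a spin manifold, and let $(g,f)$ be asymptotic to the Bryant soliton, possibly with corners. If \eqref{eq:cond} holds then $m(g,f)\geqslant0$. If $m(g,f)=0$, then there is a $C^1$ isometry from $(M,g)$ to the Bryant soliton, under which $f-f_B$ is constant.
\end{thm}

No smallness is assumed, and the topology of the compact part of $M$ is arbitrary apart from being spin. In particular no compactly supported change of $(g_B,f_B)$ can raise $R_f$ somewhere without lowering it elsewhere. The next result has no curvature hypothesis at all. In it $\Lambda(g)$ denotes Perelman's $\lambda$-functional, renormalized so that $\Lambda(g_B)=0$.

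\begin{thm}\label{thm:energy}
If $g$ is a smooth metric on a spin manifold which is asymptotic to the Bryant soliton, then $\Lambda(g)\leqslant0$. Equality holds only if $g$ is isometric to $g_B$.
\end{thm}

There is also a version for compact manifolds with boundary. For $\lambda>0$ let $h(\lambda)$ be the weighted mean curvature of the sphere of symmetry in the Bryant soliton whose intrinsic radius is $(n-1)/\lambda$, and let $h(0)=1$. This function is increasing, and satisfies
\begin{equation}\label{eq:hODE}
h^2=1+\frac{n-2+(h')^2}{n-1}\,\lambda^2,\qquad 0\leqslant h'<1.
\end{equation}
Write $D_\del$ for the Dirac operator of the boundary. By a \emph{Bryant ball} we mean a ball centered at the tip of the soliton, with the weight $f_B$ up to a constant.

\begin{thm}\label{thm:compact}
Let $M$ be a compact spin manifold with boundary, and suppose that $(g,f)$ satisfies \eqref{eq:cond}. Let $\lambda\geqslant0$ be a smooth function on $\del M$ for which $D_\del\psi=\frac{\lambda}{2}\psi$ has a non-zero solution. If $H_f\geqslant h(\lambda)$ on $\del M$, then $(M,g,f)$ is a Bryant ball and $H_f=h(\lambda)$.
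\end{thm}

\begin{cor}\label{cor:fill}
Let $M$ be a compact spin manifold with connected boundary, and suppose that $g,f$ are smooth with $R_f\geqslant-1$.
\begin{enumerate}
\item[(a)] If $\Rad(\del M)$ is the hyperspherical radius of the boundary, then
\[ \min_{\del M}H_f\leqslant h\Big(\frac{n-1}{\Rad(\del M)}\Big). \]
\item[(b)] If $\del M$ is a round sphere of radius $a$, on which $f$ is constant and $H_f>0$, then
\[ \int_{\del M}H_f\,dS\leqslant h\Big(\frac{n-1}{a}\Big)\,|\del M|. \]
\end{enumerate}
In each case equality holds exactly for Bryant balls.
\end{cor}

For the unweighted scalar curvature the counterparts of Theorem~\ref{thm:compact} go back to Hijazi-Montiel-Zhang~\cite{HMZ01} and Hijazi-Montiel-Rold\'an~\cite{HMR03}. Those of Corollary~\ref{cor:fill}(a) are due to Gromov~\cite{Gro23}, Cecchini-Hirsch-Zeidler~\cite{CHZ24}, B\"ar~\cite{Bar24}, Brendle-Tsiamis-Wang~\cite{BTW25} and Ammann-Lockman~\cite{AL26}, and that of (b) is due to Shi-Tam~\cite{ST02}. In these results the extremal metrics carry parallel or imaginary Killing spinors, and the Bryant soliton has neither. The linear Dirac equation used in such arguments would give $\sqrt{1+\lambda^2}$ in place of $h(\lambda)$. On large spheres the weighted integral of the difference grows exponentially, so that bound says nothing about the mass.

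The closest earlier positive mass theorem that we know for a ground state without Killing spinors is Brendle-Hung's proof~\cite{BH24} of the Horowitz-Myers conjecture, where the end is a torus and the method is minimal slicing. A different link between the mass and the Bryant soliton appears in Chan-Lai~\cite{CL26}, who apply the positive mass theorem to the uniqueness problem for the soliton.

The idea of our proof is as follows. The Bryant soliton is a convex hypersurface of revolution in $\mathbf{R}^{n+1}$. As in Friedrich~\cite{Fri98}, a parallel spinor restricts to a solution of a Dirac equation on it. After multiplying this spinor by $e^{-f_B/2}$, the coefficients of the equation are functions of one component $t$ of the Gauss map. But $t$ can be read off algebraically from the spinor itself. We thus get a nonlinear Dirac equation, of the type considered by Soler~\cite{Sol70}, which makes sense on any spin manifold. No map to the model is needed. For its solutions the Lichnerowicz formula becomes a sum of squares after adding a suitable divergence. This resembles the superpotential method of Boucher~\cite{Bou84} and Townsend~\cite{Tow84}, with the scalar field replaced by a function of the spinor.

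Our method does not remove the spin assumption, which is automatic for orientable $3$-manifolds. It also uses the rotational symmetry of the model, and we prove nothing about other steady solitons.

Section~\ref{sec:prelim} collects what we need about the soliton, the mass and spinors. In Section~\ref{sec:dirac} we solve the nonlinear equation and derive the basic inequality, and in Section~\ref{sec:rigid} we identify the equality case. The theorems above are proved in Section~\ref{sec:main}. The Appendix contains the proof of a lemma on the profile of the soliton.

\section{Preliminaries}\label{sec:prelim}
\subsection{The Bryant soliton}
We use the following standard facts (see~\cite{Bry05} and \cite[Chapter 1]{Chow07}). The metric $g_B=dr^2+A(r)^2g_{S^{n-1}}$ is smooth and complete with positive sectional curvature, the function $f_B$ is radial, and
\[ \Ric+\nabla^2f_B=0,\qquad R+|\nabla f_B|^2=1. \]
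As $r\to\infty$, the function $A$ grows like $\sqrt r$, the curvature and its derivatives tend to zero, $A'\to0$ and $f_B'\to-1$. So the sphere $S_r$ at distance $r$ from the tip has weighted area $e^{r+o(r)}$.

Write $A'=\cos\theta$. Then $\theta$ is a smooth odd function of $r$ with $\theta'>0$, and it increases from $0$ to $\pi/2$. Let
\[ k_1=\theta',\qquad k_2=\frac{\sin\theta}{A},\qquad V=-f_B'. \]
The sectional curvatures are $k_1k_2$ and $k_2^2$, so the soliton equations become
\begin{equation}\label{eq:soliton}
\begin{gathered}
V'=(n-1)k_1k_2,\qquad V\cot\theta=k_1+(n-2)k_2,\\
V^2+2(n-1)k_1k_2+(n-1)(n-2)k_2^2=1.
\end{gathered}
\end{equation}
By definition $h(\lambda)=V+\lambda\cos\theta$ where $\lambda=(n-1)/A$.

We now use $t=\cos\theta\in(0,1]$ as the variable, and define
\[ \alpha(t)=\frac{V}{\sin\theta},\qquad\beta(t)=k_2. \]
Extend $\alpha$ to an even function and $\beta$ to an odd function on $[-1,1]$, with $\alpha(0)=1$ and $\beta(0)=0$. Writing $\alpha'=d\alpha/dt$, we set
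\[ k=\beta+(1-t^2)\alpha',\qquad c=\frac{\alpha^2}{n}+2\alpha'\beta+(1-t^2)(\alpha')^2. \]

\begin{lem}\label{lem:profile}
The function $\alpha$ is positive and $C^1$ on $[-1,1]$, $\beta$ is continuous, and $k=k_1$ for $t>0$. In addition the following hold.
\begin{enumerate}
\item[(a)] For $\lambda\geqslant0$ we have $\alpha(t)\sqrt{1-t^2}+\lambda t\leqslant h(\lambda)$. Equality holds for exactly one $t$, and this $t$ lies in $[0,1)$.
\item[(b)] At $\lambda=(n-1)/A$ we have $h'=A'$ and $0\leqslant h''\leqslant A^2$. Equation \eqref{eq:hODE} holds.
\item[(c)] $\alpha^2+2t\alpha\beta-(n-1)\beta^2=1+k^2-\beta^2$.
\item[(d)] $c(t)>0$ for $|t|<1$.
\end{enumerate}
\end{lem}
The proof is in the Appendix.

\subsection{The mass and Perelman's energy}
\begin{defn}
Let $M$ be a manifold without boundary, in which the complement of a compact set is identified with $\{r>r_0\}\subset\mathbf{R}^n$. The pair $(g,f)$ is asymptotic to the Bryant soliton if for some $\tau\in(\frac12,1)$ and $s\in(0,1)$ the differences
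\[ q=g-g_B,\qquad\phi=f-f_B \]
have $C^{2,s}$ norm $O(e^{-\tau r})$ on unit balls. A metric $g$ is asymptotic to the soliton if $q$ satisfies this condition.
\end{defn}

Since the weighted area of $S_r$ is about $e^r$, the condition $\tau>1/2$ is the analog of the usual decay rate $(n-2)/2$. Write $M_r$ for the compact region bounded by $S_r$. Define the one-form
\[ U=\dv q-q(\nabla f_B,\cdot)-d\tr q+2\,d\phi, \]
with all operations taken with respect to $g_B$. The mass is
\[ m(g,f)=\lim_{r\to\infty}m_r,\qquad m_r=\int_{S_r}U(\del_r)\,e^{-f_B}\,dS_{g_B}. \]
With Euclidean space in place of the soliton, this is the weighted ADM mass of~\cite{BO22}.

It is convenient to encode the curvature in the signed measure
\[ d\sigma=(R_f+1)e^{-f}dV+2\big(H_f(\Sigma_-)-H_f(\Sigma_+)\big)e^{-f}dS|_\Sigma, \]
so that \eqref{eq:cond} says $\sigma\geqslant0$. Linearizing $R_f$ as in~\cite{Per02}, and using $\Ric+\nabla^2f_B=0$, gives
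\[ R_f+1=e^{f_B}\dv(e^{-f_B}U)+O(e^{-2\tau r}). \]
As $2\tau>1$, the divergence theorem shows that
\[ \mathcal{F}(g,f)=\lim_{r\to\infty}\big(\sigma(M_r)-m_r\big) \]
exists and is finite. In particular, if $\sigma\geqslant0$ then the mass exists in $(-\infty,\infty]$. The functional $\mathcal{F}$ is Perelman's energy, renormalized in the manner of~\cite{Has11,DO20}. We define
\[ \Lambda(g)=\inf_f\mathcal{F}(g,f), \]
where $f$ ranges over the smooth functions for which $(g,f)$ is asymptotic to the soliton.

The next lemma relates the mass to the function $h$.

\begin{lem}\label{lem:mass}
For large $r$ there is a constant $\lambda_r>0$ such that $\lambda_r/2$ is an eigenvalue of the Dirac operator $D_\del$ of $(S_r,g)$, and
\[ \sup_{S_r}|h(\lambda_r)-H_f|\leqslant e^{-\tau r+o(r)},\qquad
2\int_{S_r}\big(h(\lambda_r)-H_f\big)e^{-f}dS_g=m_r+o(1). \]
\end{lem}
\begin{proof}
We write $\approx$ for equality up to an error bounded by $e^{-2\tau r+o(r)}$. Let $\lambda^0=(n-1)/A$, let $\tr_Sq$ be the trace of $q$ along $S_r$, and let $T$ be its mean value.

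On the round sphere $(S_r,g_B)$ the eigenspace of $\lambda^0/2$ consists of Killing spinors. They have constant length, and their energy-momentum tensors are constant multiples of the metric. By the variation formula of Bourguignon-Gauduchon~\cite{BG92}, all of these eigenvalues therefore have the same first variation $-T/(4A)$. The remainder is quadratic in the $C^1$ norm of $q$, up to a power of $A$ coming from the rescaling to the unit sphere. So there is an eigenvalue with $\lambda_r\approx\lambda^0-T/(2A)$, and Lemma~\ref{lem:profile}(b) gives
\[ 2h(\lambda_r)\approx2h(\lambda^0)-\frac{A'}{A}\,T. \]
The first variation of the weighted mean curvature gives
\[ 2H_f\approx2h(\lambda^0)-U(\del_r)-\dv_{S_r}\big(q(\del_r,\cdot)^\top\big)-\frac{A'}{A}\tr_Sq. \]
Subtracting proves the first claim. On integrating over $S_r$ the divergence drops out and the trace terms cancel. The errors, including the one from the change of measure, contribute at most $e^{(1-2\tau)r+o(r)}\to0$.
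\end{proof}

\subsection{Spinors on manifolds with corners}\label{sec:spin}
Let $M$ be a compact spin manifold with boundary, with spinor bundle $S$ and Dirac operator $D$. We write $\ip{\cdot}{\cdot}$ for the real part of the Hermitian product. With $\nu$ the outward normal, the boundary Dirac operator on $S|_{\del M}$ is
\[ D_\del=\nabla_\nu+\nu\cdot D+H/2. \]
It anticommutes with $\nu\cdot$, and its eigenvalues are those of the intrinsic Dirac operator of $\del M$ together with their negatives.

We will work with pairs $\Xi=(\Psi,\Phi)$ of sections of $S\otimes\mathbf{C}^N$. For an orthonormal frame $e_i$ let
\[ \gamma_i\Xi=(e_i\cdot\Phi,\,-e_i\cdot\Psi),\qquad G\Xi=(\Psi,-\Phi),\qquad\D=\sum_i\gamma_i\nabla_i. \]
Then $G,\gamma_1,\ldots,\gamma_n$ are anticommuting Hermitian involutions, and $\D\Xi=(D\Phi,-D\Psi)$. For a vector $Z$ we write $\gamma(Z)=\sum Z_i\gamma_i$.

Apply the Lichnerowicz formula on the two sides of $\Sigma$ and add. The terms involving the Dirac operator of $\Sigma$ cancel, and for $\Xi\in H^1$ we get
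\begin{equation}\label{eq:Lich}
\begin{aligned}
\int_M\big(4|\nabla\Xi|^2-4|\D\Xi|^2+R|\Xi|^2\big)
&+2\int_\Sigma\big(H(\Sigma_-)-H(\Sigma_+)\big)|\Xi|^2\\
&=\int_{\del M}\big(4\ip{D_\del\Xi}{\Xi}-2H|\Xi|^2\big).
\end{aligned}
\end{equation}

We use spectral boundary conditions, as in~\cite{HMZ01}, but shifted in opposite directions for $\Psi$ and $\Phi$. Given a smooth function $\lambda$ on $\del M$, let $\mathcal{H}$ be the space of $(\Psi,\Phi)\in H^1(M,S\oplus S)$ such that
\begin{itemize}
\item $\Psi|_{\del M}$ lies in the non-positive spectral subspace of $D_\del-\lambda/2$,
\item $\Phi|_{\del M}$ lies in the non-positive spectral subspace of $D_\del+\lambda/2$.
\end{itemize}
For $\Xi\in\mathcal{H}\otimes\mathbf{C}^N$ we then have
\begin{equation}\label{eq:APS}
\int_{\del M}\big(2\ip{D_\del\Xi}{\Xi}-\lambda\ip{G\Xi}{\Xi}\big)\leqslant0.
\end{equation}

\begin{lem}\label{lem:index}
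The operator $\D:\mathcal{H}\to L^2$ is Fredholm, with index $\dim\ker(D_\del-\lambda/2)$, and $\Vert\Xi\Vert_{H^1}\leqslant C(\Vert\D\Xi\Vert_{L^2}+\Vert\Xi\Vert_{L^2})$ on $\mathcal{H}$.
\end{lem}
\begin{proof}
Suppose first that $g$ is smooth. Both conditions are of generalized Atiyah-Patodi-Singer type. By B\"ar-Ballmann~\cite{BB12} they are elliptic, so the estimate and the Fredholm property hold. Since
\[ \nu\cdot(D_\del-\lambda/2)=-(D_\del+\lambda/2)\,\nu\cdot, \]
the adjoint of the condition on $\Psi$ is the strictly negative spectral subspace of $D_\del+\lambda/2$. If we imposed this on $\Phi$, the two indices would add up to zero. Our condition on $\Phi$ is larger by $\ker(D_\del+\lambda/2)$, which $\nu\cdot$ identifies with $\ker(D_\del-\lambda/2)$. This gives the index.

If $g$ has corners, join it linearly to a smooth metric which agrees with it near $\del M$, and identify the spinor bundles along this path as in~\cite{BG92}. We obtain a norm continuous path of elliptic operators $\mathcal{H}\to L^2$. They have Lipschitz leading coefficients and bounded lower order ones, and they coincide near $\del M$. The elliptic estimate holds for each of them by freezing coefficients. So they are semi-Fredholm, and the index is constant along the path.
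\end{proof}

\section{A nonlinear Dirac equation}\label{sec:dirac}
Throughout this section $M$ is a compact spin manifold with boundary, possibly with corners along $\Sigma$. Where $\Xi\neq0$ we define
\[ \xi=\frac{\Xi}{|\Xi|},\qquad t=\ip{G\xi}{\xi},\qquad Z_i=\ip{\gamma_i\xi}{\xi},\qquad\delta=1-t^2-|Z|^2. \]
The spinors $G\xi,\gamma_1\xi,\ldots,\gamma_n\xi$ are orthonormal. The component of $\xi$ orthogonal to them is
\[ \xi^\perp=\xi-tG\xi-\gamma(Z)\xi,\qquad\text{with}\qquad|\xi^\perp|^2=\ip{\xi^\perp}{\xi}=\delta. \]
In particular $\delta\geqslant0$. The equation that we study is
\begin{equation}\label{eq:Dirac}
2\D\Xi=\big(\alpha(t)+\beta(t)G\big)\Xi,
\end{equation}
where the right side is understood to be zero where $\Xi=0$.

\begin{lem}\label{lem:exist}
If $\ker(D_\del-\lambda/2)\neq0$, then for some $N$ Equation~\eqref{eq:Dirac} has a non-zero solution $\Xi\in\mathcal{H}\otimes\mathbf{C}^N$.
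\end{lem}
\begin{proof}
Let $\mathcal{A}$ be the set of pairs $(a,b)$ of real $L^\infty$ functions with $|a|\leqslant\max\alpha$ and $|b|\leqslant\max\beta$. It is convex, and it is compact and metrizable in the weak-$*$ topology. For $(a,b)\in\mathcal{A}$ let
\[ K(a,b)=\ker(2\D-a-bG)\subset\mathcal{H}. \]
The zeroth order term is a compact perturbation, so $K(a,b)\neq0$ by Lemma~\ref{lem:index}. The elliptic estimate shows that the $L^2$ unit balls of all the $K(a,b)$ lie in one compact subset of $L^2$. Hence their dimensions are bounded by some $N$.

Let $W(a,b)\subset L^1\times L^1$ be the set of pairs
\[ w=(w_+,w_-)=\Big(\sum_j|\Psi_j|^2,\ \sum_j|\Phi_j|^2\Big), \]
where $(\Psi_j,\Phi_j)$ is a finite family in $K(a,b)$ and $\int_M(w_++w_-)=1$. This set is non-empty and convex. By diagonalizing a non-negative Hermitian form on $K(a,b)$ we see that $N$ terms always suffice. So all the sets $W(a,b)$ lie in a fixed compact convex set $\mathcal{C}\subset L^1\times L^1$ of pairs of non-negative functions.

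The set-valued map $W$ has closed graph. Indeed, suppose that $(a_l,b_l)\to(a,b)$ weakly-$*$ and $w_l\in W(a_l,b_l)$. Along a subsequence the corresponding $N$-tuples converge weakly in $H^1$ and strongly in $L^2$, and this is enough to pass to the limit in the equation.

In the other direction, for $w\in\mathcal{C}$ let $P(w)$ be the set of $(a,b)\in\mathcal{A}$ such that
\[ (a,b)=(\alpha,\beta)\Big(\frac{w_+-w_-}{w_++w_-}\Big)\quad\text{a.e. on }\{w_++w_->0\}. \]
This set is non-empty and convex. The map $P$ also has closed graph: if $w_l\to w$ in $L^1$, then along a subsequence the prescribed values converge boundedly a.e.\ on $\{w_++w_->0\}$.

The Kakutani-Fan-Glicksberg theorem~\cite{Fan52} states that a set-valued self-map of a compact convex subset of a locally convex space has a fixed point, if it has closed graph and non-empty convex values. We apply it to $((a,b),w)\mapsto P(w)\times W(a,b)$ on $\mathcal{A}\times\mathcal{C}$. At a fixed point, the $N$-tuple which represents $w$ solves \eqref{eq:Dirac}.
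\end{proof}

The heart of the argument is the following pointwise identity. Define
\begin{gather*}
\zeta_i=2\nabla_i\xi,\qquad\eta=\beta G\xi+\frac{\alpha}{n}\xi^\perp,\qquad
\zeta^0_i=-\alpha'Z_i(G-t)\xi+\gamma_i\eta,\\
Y=\alpha(t)|\Xi|^2Z,\qquad Q=|\Xi|^2\big(|\zeta-\zeta^0|^2+c(t)\delta\big),
\end{gather*}
with $Y=0$ and $Q=0$ where $\Xi=0$. We have $Q\geqslant0$ by Lemma~\ref{lem:profile}(d), since $\delta=0$ when $|t|=1$. The vector field $Y$ is a $C^1$ function of $\Xi$, homogeneous of degree two, so $Y\in W^{1,1}$ if $\Xi\in H^1$.

\begin{lem}\label{lem:identity}
If $\Xi\in H^1$ solves \eqref{eq:Dirac}, then almost everywhere
\begin{equation}\label{eq:identity}
4|\nabla\Xi|^2-4|\D\Xi|^2+2\dv Y=4\big|\nabla|\Xi|\big|^2+|\Xi|^2+Q.
\end{equation}
Moreover, where $\Xi\neq0$, the equations
\begin{equation}\label{eq:system}
\nabla t=-kZ,\qquad\nabla Z=t\beta\,g+t\alpha'\,Z\otimes Z,\qquad\nabla\log|\Xi|^2=\alpha Z
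\end{equation}
hold up to errors bounded by $C(|\zeta-\zeta^0|+\sqrt\delta)$, with $C$ depending only on $n$.
\end{lem}
\begin{proof}
All the terms in \eqref{eq:identity} vanish a.e.\ on $\{\Xi=0\}$, so we work where $\Xi\neq0$. With $\omega=\nabla\log|\Xi|^2$, Equation~\eqref{eq:Dirac} reads
\begin{equation}\label{eq:unit}
\gamma(\omega)\xi+\sum_i\gamma_i\zeta_i=\alpha\xi+\beta G\xi.
\end{equation}
Since $\ip{\zeta_i}{\xi}=0$, we have $\nabla_it=\ip{\zeta_i}{(G-t)\xi}$, and
\begin{align*}
4|\nabla\Xi|^2-4\big|\nabla|\Xi|\big|^2&=|\Xi|^2|\zeta|^2,\\
4|\D\Xi|^2&=|\Xi|^2(\alpha^2+2t\alpha\beta+\beta^2),\\
\dv(|\Xi|^2Z)=2\ip{\D\Xi}{\Xi}&=|\Xi|^2(\alpha+t\beta).
\end{align*}
So \eqref{eq:identity} is equivalent to $I=1+|\zeta-\zeta^0|^2+c\delta$, where
\[ I=|\zeta|^2+\alpha^2-\beta^2+2\alpha'\sum_iZ_i\ip{\zeta_i}{(G-t)\xi}. \]

The spinor $\eta$ is orthogonal to each $\gamma_i\xi$. Pairing \eqref{eq:unit} with $\eta$ therefore eliminates $\omega$, and gives
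\[ \sum_i\ip{\zeta_i}{\gamma_i\eta}=t\alpha\beta+\beta^2+\frac{\alpha^2\delta}{n}. \]
Completing the square, we find
\begin{equation}\label{eq:I}
I=|\zeta-\zeta^0|^2-|\zeta^0|^2+\alpha^2+2t\alpha\beta+\beta^2+\frac{2\alpha^2\delta}{n}.
\end{equation}

To compute $|\zeta^0|^2$, note that the Clifford relations give
\begin{equation}\label{eq:Cliff}
\ip{\gamma_iG\xi}{\xi}=0,\qquad\ip{\gamma_iG\xi}{G\xi}=-Z_i,\qquad\ip{\gamma_iG\xi}{\gamma_j\xi}=t\,g_{ij}.
\end{equation}
It follows that $\ip{\gamma_iG\xi}{\xi^\perp}=tZ_i-tZ_i=0$, and so $\ip{(G-t)\xi}{\gamma_i\eta}=-\beta Z_i$. We also have $|(G-t)\xi|^2=1-t^2$ and $|\eta|^2=\beta^2+\alpha^2\delta/n^2$. Hence
\[ |\zeta^0|^2=|Z|^2\big((1-t^2)(\alpha')^2+2\alpha'\beta\big)+n\beta^2+\frac{\alpha^2\delta}{n}. \]
Now substitute $|Z|^2=1-t^2-\delta$, and use that $(1-t^2)\big((1-t^2)(\alpha')^2+2\alpha'\beta\big)=k^2-\beta^2$. Equation~\eqref{eq:I} becomes
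\[ I=|\zeta-\zeta^0|^2+\big[\alpha^2+2t\alpha\beta-(n-1)\beta^2-k^2+\beta^2\big]+c\delta. \]
The bracket equals $1$ by Lemma~\ref{lem:profile}(c), which proves \eqref{eq:identity}.

For the last claim we use
\[ \nabla_it=\ip{\zeta_i}{G\xi},\qquad\nabla_iZ_j=\ip{\zeta_i}{\gamma_j\xi},\qquad\omega_j=\alpha Z_j-\sum_i\ip{\gamma_i\zeta_i}{\gamma_j\xi}, \]
the third of which comes from \eqref{eq:unit}. By \eqref{eq:Cliff} we have
\begin{gather*}
\ip{\zeta^0_i}{G\xi}=-kZ_i,\qquad\sum_i\ip{\gamma_i\zeta^0_i}{\gamma_j\xi}=0,\\
\ip{\zeta^0_i}{\gamma_j\xi}=t\alpha'Z_iZ_j+t\beta g_{ij}+O(\sqrt\delta).
\end{gather*}
Replacing $\zeta$ by $\zeta^0$ therefore gives \eqref{eq:system}.
\end{proof}

Integrating the identity gives our basic inequality. It requires no assumption on the curvature.

\begin{prop}\label{prop:main}
Let $\lambda\geqslant0$, let $\Xi\in\mathcal{H}\otimes\mathbf{C}^N$ solve \eqref{eq:Dirac}, and let $u=|\Xi|e^{f/2}$. Then
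\begin{equation}\label{eq:main}
\int_M\big(4|\nabla u|^2e^{-f}+Q\big)\,dV+\int_Mu^2\,d\sigma\leqslant2\int_{\del M}\big(h(\lambda)-H_f\big)u^2e^{-f}\,dS.
\end{equation}
If equality holds, then $Z$ is a positive multiple of $\nu$ at almost every boundary point where $\Xi\neq0$.
\end{prop}
\begin{proof}
Since $|Z|\leqslant\sqrt{1-t^2}$, Lemma~\ref{lem:profile}(a) implies that on $\del M$
\begin{equation}\label{eq:flux}
\ip{Y}{\nu}\leqslant\alpha\sqrt{1-t^2}\,|\Xi|^2\leqslant h(\lambda)|\Xi|^2-\lambda\ip{G\Xi}{\Xi}.
\end{equation}
Integrate \eqref{eq:identity} over $M$, and use \eqref{eq:Lich}, \eqref{eq:flux} and \eqref{eq:APS}. We get
\[
\begin{aligned}
\int_M\Big(4\big|\nabla|\Xi|\big|^2+(R+1)|\Xi|^2+Q\Big)&+2\int_\Sigma\big(H(\Sigma_-)-H(\Sigma_+)\big)|\Xi|^2\\
&\leqslant2\int_{\del M}\big(h(\lambda)-H\big)|\Xi|^2.
\end{aligned}
\]
Now substitute $|\Xi|=ue^{-f/2}$ and integrate the cross term by parts on each side of $\Sigma$. This replaces $R$ and $H$ by $R_f$ and $H_f$, and gives \eqref{eq:main}. Equality in \eqref{eq:flux} forces $t\in[0,1)$ and $Z=\sqrt{1-t^2}\,\nu$.
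\end{proof}

\section{The equality case}\label{sec:rigid}
We now show that the system \eqref{eq:system} characterizes the soliton. The argument only uses that the metric is Lipschitz, so the corner needs no separate treatment.

\begin{lem}\label{lem:rigid}
Suppose that $t$ and $Z$ are locally Lipschitz on $M$, with $t^2+|Z|^2=1$, and that almost everywhere
\begin{equation}\label{eq:rigid}
\nabla t=-kZ,\qquad\nabla Z=t\beta\,g+t\alpha'\,Z\otimes Z,\qquad\nabla f=-\alpha Z.
\end{equation}
If $M$ is compact and $Z$ is a positive multiple of $\nu$ on $\del M$, then $(M,g,f)$ is a Bryant ball. If $(g,f)$ is asymptotic to the Bryant soliton, then $(M,g)$ is isometric to the soliton, and $f-f_B$ is constant. In both cases the isometry is $C^1$.
\end{lem}
\begin{proof}
In both cases $f$ is $C^1$ and attains its maximum at an interior point $o$. There $Z=0$ and $t=\pm1$. The system is unchanged under $t\mapsto-t$, so we can assume $t(o)=1$.

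On $\{t>0\}$ define $\rho\geqslant0$ by $A'(\rho)=t$. Since $A''=-k_1\sin\theta$, where $\rho>0$ the equations give
\begin{equation}\label{eq:rho}
\nabla\rho=\frac{Z}{|Z|}=:X,\qquad\nabla X=\frac{A'(\rho)}{A(\rho)}\,(g-d\rho^2),\qquad\nabla f=f_B'(\rho)X.
\end{equation}
So $\rho$ is locally $1$-Lipschitz, while $\rho\to\infty$ as $t\to0$. As $M$ is connected, $t>0$ everywhere. It also follows that $f-f_B(\rho)$ is constant.

At a zero of $Z$ the right side of the equation for $\nabla Z$ equals $\beta(1)g$, with $\beta(1)>0$. Hence the zeros are isolated. The vector field $X$ is locally Lipschitz away from them, and the flow of $-X$ carries any point $x$ to a zero in time $\rho(x)$. The sets of points flowing to the different zeros are open and disjoint. So $o$ is the only zero, and $\rho$ is the distance from $o$.

Let $L$ be a small level set of $\rho$, which is connected. In the compact case $\rho$ is locally constant on $\del M$, so all flow lines starting on $L$ reach $\del M$ at the same value $\rho_0$. The flow therefore identifies $M\setminus\{o\}$ with $(0,\rho_0]\times L$, or with $(0,\infty)\times L$ in the non-compact case, and this identification is locally bi-Lipschitz. By \eqref{eq:rho}, the Lie derivative of $A(\rho)^{-2}(g-d\rho^2)$ along $X$ vanishes almost everywhere. Integrating along flow lines, we find
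\[ g=d\rho^2+A(\rho)^2g_L \]
for a fixed metric $g_L$ on $L$.

The tangent cone of $M$ at $o$ is Euclidean because $g$ is continuous, and it is also the cone over $(L,g_L)$. So $(L,g_L)$ is isometric to the unit sphere as a length space. We obtain a distance preserving homeomorphism from $M$ to a Bryant ball, or to the whole soliton. Such a map between Lipschitz metrics is $C^1$, by Taylor~\cite{Tay06}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}
We begin with the compact case.

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $\Xi$ be given by Lemma~\ref{lem:exist}. The left side of \eqref{eq:main} is a sum of non-negative terms, and the right side is non-positive. So equality holds, $u$ is a positive constant, $Q=0$ and $H_f=h(\lambda)$. From $Q=0$ we get $\zeta=\zeta^0$ and $\delta=0$, so \eqref{eq:system} holds exactly. As $|\Xi|^2$ is a constant multiple of $e^{-f}$, this is the system \eqref{eq:rigid}. In particular $t$ and $Z$ have bounded derivatives, and are Lipschitz. By the equality case of Proposition~\ref{prop:main} we can apply Lemma~\ref{lem:rigid}.
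\end{proof}

In the non-compact case $H_f$ is not constant on $S_r$, and the mass only controls its mean value. The gradient term in \eqref{eq:main} makes up for this.

\begin{proof}[Proof of Theorem~\ref{thm:pmt}]
We can assume that $m=m(g,f)$ is finite. For large $r$, apply Lemma~\ref{lem:exist} on $M_r$ with the constant $\lambda_r$ from Lemma~\ref{lem:mass}. We obtain $\Xi_r$, and the corresponding $u_r$ and $Q_r$. If $u_r$ vanished on $S_r$, then \eqref{eq:main} would force $u_r\equiv0$. So we can normalize by
\[ \int_{S_r}u_r^2\,d\mu=1, \]
where $\mu$ is the rotation invariant probability measure on $S_r$. Let $\bar u_r$ be the mean of $u_r$ on $S_r$, and set
\[ v_r=\int_{S_r}(u_r-\bar u_r)^2\,d\mu=1-\bar u_r^2,\qquad E_r=\int_{M_r}|\nabla u_r|^2e^{-f}\,dV. \]
The trace and Poincar\'e inequalities on the shell $M_r\setminus M_{r-1}$ give
\begin{equation}\label{eq:var}
v_r\leqslant e^{-r+o(r)}E_r.
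\end{equation}

By Lemma~\ref{lem:mass}, the right side of \eqref{eq:main} has the form $\int_{S_r}\chi_ru_r^2\,d\mu$, with
\[ \int_{S_r}\chi_r\,d\mu=m+o(1),\qquad\sup|\chi_r|\leqslant e^{(1-\tau)r+o(r)}. \]
From $u_r^2-1=(u_r-\bar u_r)(u_r+\bar u_r)-v_r$ we get $\int|u_r^2-1|\,d\mu\leqslant3\sqrt{v_r}$. Using \eqref{eq:var} and $\tau>1/2$, it follows that
\[ \int_{S_r}\chi_ru_r^2\,d\mu\leqslant m+o(1)+e^{(\frac12-\tau)r+o(r)}\sqrt{E_r}\leqslant m+o(1)+E_r. \]
So \eqref{eq:main} implies
\begin{equation}\label{eq:final}
3E_r+\int_{M_r}Q_r\,dV+\int_{M_r}u_r^2\,d\sigma\leqslant m+o(1),
\end{equation}
and therefore $m\geqslant0$.

Suppose now that $m=0$. Then $E_r\to0$, and $\bar u_r\to1$ by \eqref{eq:var}. The reciprocal of the weighted area of the spheres is integrable at infinity. So by the Cauchy-Schwarz inequality, the mean of $u_r$ over a fixed large sphere differs from $\bar u_r$ by at most $C\sqrt{E_r}$. Hence $u_r\to1$ in $H^1_{loc}$.

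Next, $\int Q_r\to0$ implies that $u_r|\zeta-\zeta^0|\to0$ in $L^2_{loc}$. Since $\delta\leqslant1-t^2$ and $c>0$ on $(-1,1)$, for each $\epsilon>0$ we have $\delta\leqslant\epsilon+C_\epsilon\,c(t)\delta$. Thus $u_r\sqrt\delta\to0$ in $L^2_{loc}$ too. Write $t_r,Z_r$ for the quantities associated with $\Xi_r$, extended by zero where $\Xi_r=0$. By the second part of Lemma~\ref{lem:identity},
\begin{align*}
\nabla(u_rt_r)&=-u_r\,k(t_r)Z_r+o(1),\\
\nabla(u_rZ_r)&=u_rt_r\big(\beta(t_r)g+\alpha'(t_r)Z_r\otimes Z_r\big)+o(1),\\
u_r\nabla f&=-u_r\,\alpha(t_r)Z_r+o(1),
\end{align*}
where the errors tend to zero in $L^2_{loc}$. In particular $u_rt_r$ and $u_rZ_r$ are bounded in $H^1_{loc}$. Along a subsequence they converge, weakly in $H^1_{loc}$ and almost everywhere, to limits $t$ and $Z$. These satisfy $t^2+|Z|^2=1$ and \eqref{eq:rigid}, so they are locally Lipschitz. Lemma~\ref{lem:rigid} completes the proof.
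\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Fix a smooth function $f_0$ which equals $f_B$ near infinity. Let
\[ P=R_{f_0}+1,\qquad L=-4(\Delta-\nabla f_0\cdot\nabla)+P. \]
We have $P=O(e^{-\tau r})$, so $P$ lies in $L^2(e^{-f_0}dV)$, and $L$ is self-adjoint on this space. If $f=f_0-2\log(1+v)$, then $R_f+1=(1+v)^{-1}L(1+v)$. Integrating by parts gives
\[ \mathcal{F}(g,f)=\mathcal{F}(g,f_0)+J(v),\qquad J(v)=\int_M\big(4|\nabla v|^2+Pv^2+2Pv\big)e^{-f_0}\,dV. \]
For $(g_B,f_B)$ we have $P=0$, which confirms that $\Lambda(g_B)=0$.

Suppose that $\Lambda(g)\geqslant0$. Replacing $1+v$ by $|1+v|$ does not change $J$, so by approximation $J$ is bounded below on all of $C_c^\infty(M)$. Hence $L\geqslant0$. Near infinity
\begin{equation}\label{eq:barrier}
Le^{-\tau r}=\big(4\tau(1-\tau)+o(1)\big)e^{-\tau r},
\end{equation}
so the essential spectrum of $L$ has a positive lower bound. Note also that $L^2$ solutions of $Lv=0$ or $Lv=-P$ tend to zero at infinity, by local elliptic estimates.

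We claim that $L$ is invertible. Otherwise its kernel is spanned by a function $w>0$. Since $J$ is bounded below on the multiples of $w$, we have $\int Pw\,e^{-f_0}dV=0$, and so we can solve $Lv=-P$ in $L^2$. For each $a\in\mathbf{R}$ the function $1+v+aw$ is annihilated by $L$, and tends to $1$ at infinity. For the least $a$ which makes it non-negative, it has a zero. This contradicts the strong maximum principle, and proves the claim.

Now solve $Lv=-P$, so that $L(1+v)=0$. The negative part of $1+v$ has compact support, and the quadratic form of $L$ vanishes on it. So it is zero, and then $1+v>0$ by the strong maximum principle. The barrier \eqref{eq:barrier} and the Schauder estimates show that $v=O(e^{-\tau r})$ in $C^{2,s}$. Thus $f=f_0-2\log(1+v)$ is admissible and has $R_f=-1$. By Theorem~\ref{thm:pmt},
\[ 0\leqslant\Lambda(g)\leqslant\mathcal{F}(g,f)=-m(g,f)\leqslant0. \]
So $\Lambda(g)=0$ and $m(g,f)=0$, and $g$ is isometric to $g_B$.
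\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fill}]
Bryant balls give equality in both parts, by the definition of $h$.

(a) The number $\Rad(\del M)$ is the largest $a$ for which there is a $1$-Lipschitz map of non-zero degree from $\del M$ to the round sphere of radius $a$. B\"ar~\cite{Bar24} proved that the Dirac operator of a closed connected spin $(n-1)$-manifold has an eigenvalue of absolute value at most $(n-1)/(2\Rad)$. So we can apply Theorem~\ref{thm:compact} with a constant $\lambda\leqslant(n-1)/\Rad(\del M)$. Since $h$ is increasing, the result follows.

(b) We adapt the extension used by Shi-Tam~\cite{ST02}, which is due to Bartnik~\cite{Bar93}. Choose $r_0$ with $A(r_0)=a$, and add a constant to $f$ so that $f=f_B(r_0)$ on $\del M$. Let $\bar h(r)$ be the weighted mean curvature of $S_r$ in the soliton, and let $\bar R=(n-1)(n-2)/A^2$. From \eqref{eq:hODE} and Lemma~\ref{lem:profile}(b) we have $\bar h^2+\del_r\bar h=1+\bar R$.

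On $\{r\geqslant r_0\}$ consider the metric $w^2dr^2+A^2g_{S^{n-1}}$ with the weight $f_B$. The sphere $S_r$ has $H_f=\bar h/w$, and the equation $R_f=-1$ is equivalent to
\[ 2\bar h\,\del_rw=2w^2\Delta_{S_r}w+(1+\bar R)(w-w^3). \]
We solve this with the initial value $\bar h(r_0)/H_f>0$. For solutions depending only on $r$, the function $y=1-w^{-2}$ satisfies $\bar h\,y'=-(1+\bar R)y$. Comparison with these solutions, together with parabolic estimates, shows that $w$ exists for all $r\geqslant r_0$, and that $w-1$ and its derivatives are bounded by $e^{-r+o(r)}$. Moreover
\[ \frac{d}{dr}\int_{S_r}\bar h\Big(1-\frac1w\Big)e^{-f_B}dS=-(1+\bar R)\int_{S_r}\frac{(w-1)^2}{2w}\,e^{-f_B}dS\leqslant0. \]

Glue this end to $M$. The result is a spin manifold with a corner, which is asymptotic to the soliton and satisfies \eqref{eq:cond}. On the end $U(\del_r)=\bar h(w^2-1)$, so the monotone quantity above tends to half the mass. By Theorem~\ref{thm:pmt} it is non-negative at $r=r_0$, and this is the required inequality. If equality holds then $w\equiv1$. In that case $H_f=h((n-1)/a)$ on $\del M$, and Theorem~\ref{thm:compact} applies.
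\end{proof}

\section{Appendix - Proof of Lemma~\ref{lem:profile}}
Let $K=k_2-k_1$. By \eqref{eq:soliton},
\[ \frac{dV}{d\theta}=(n-1)k_2,\qquad K=(n-1)k_2-V\cot\theta. \]
Hence $d\alpha/d\theta=K/\sin\theta$. In terms of $t$ this says $(1-t^2)\alpha'=k_1-k_2$, which is the claim that $k=k_1$.

Near the tip $\alpha$ and $\beta$ are smooth even functions of $\theta$, so they are smooth functions of $t$ up to $t=1$. At the tip $k_1=k_2$ and $\alpha=(n-1)k_2>0$. As $t\to0$ we have $V\to1$, and the second equation in \eqref{eq:soliton} shows that $k_1,k_2\to0$. So $\alpha\to1$, $\alpha'\to0$ and $\beta\to0$, and the extended functions have the stated regularity.

(a) For $t\in[0,1]$ the expression is $V+\lambda t$, and $dV/dt=-(n-1)/A$. Since $A$ decreases from $\infty$ to $0$ as $t$ goes from $0$ to $1$, the expression is strictly concave. Its maximum is at $A=(n-1)/\lambda$, or at $t=0$ if $\lambda=0$, and the maximum value is $h(\lambda)$. Negative $t$ give smaller values, since $\alpha$ is even.

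(b) Differentiating $h=V+\lambda t$, and using $dV/dt=-\lambda$, gives $h'=t=A'$. Then $h''=k_1A^2\tan\theta/(n-1)$, which is at most $A^2$ because $k_1\leqslant V\cot\theta\leqslant\cot\theta$. Eliminating $k_1$ from the last two equations in \eqref{eq:soliton} gives
\[ V^2+2\lambda tV-\frac{n-2}{n-1}\lambda^2(1-t^2)=1, \]
and this is \eqref{eq:hODE}.

(c) Both sides are even and continuous, so we can take $t>0$. We have $\alpha^2=V^2+t^2\alpha^2$ and $t\alpha+\beta=k_1+(n-1)k_2$. Therefore
\[
\begin{aligned}
\alpha^2+2t\alpha\beta-(n-1)\beta^2-k^2+\beta^2&=V^2+\big(k_1+(n-1)k_2\big)^2-(n-1)k_2^2-k_1^2\\
&=V^2+2(n-1)k_1k_2+(n-1)(n-2)k_2^2=1.
\end{aligned}
\]

(d) The function $c$ is even, and $c(0)=1/n$. For $0<t<1$ we have
\[ (1-t^2)\,c=\frac{V^2}{n}-K(k_1+k_2). \]
Since $n\geqslant3$, we know that $0<k_1+k_2\leqslant V\cot\theta$. So it is enough to show that $K<F$ for $\theta\in(0,\pi/2)$, where $F=V\tan\theta/n$.

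From the definitions $dk_2/dr=-Kk_2\cot\theta$, and we also have $d(V\cot\theta)/d\theta=K\cot\theta-V$. Together these give
\[ \frac{dK}{d\theta}=V-\Big(1+(n-1)\frac{k_2}{k_1}\Big)K\cot\theta. \]
At any $\theta>0$ where $K\geqslant F$ we have $k_2>k_1$, and so
\[ \frac{dK}{d\theta}<V-nK\cot\theta\leqslant0<\frac{dF}{d\theta}. \]
If there were such a point, then $K-F$ would be positive and strictly decreasing on the whole interval to its left. This is impossible, because $K-F\to0$ as $\theta\to0$. \qed

\end{document}
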